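\documentclass{amsart}
\usepackage{amssymb,geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\HS}{{\rm HS}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\lev}{lev}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Complete localization with discrete disorder]{Localization at all energies for the two-dimensional Anderson model with finitely valued potentials}
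\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix any $\lambda_0>0$. For an open dense set of single-site laws, we prove that the Anderson model on $\Z^2$ is exponentially and dynamically localized on its whole spectrum, at every coupling $\lambda\ge\lambda_0$. This set contains finitely supported laws arbitrarily close to the Bernoulli law, although we do not reach the Bernoulli law itself. A generic law, which is singular, is localized at every positive coupling. The proof starts from potentials with a small Cauchy summand, treated by the port method of OpenAI. The main new ingredient is a Wegner estimate for atomic laws, valid in every dimension, which makes localization stable under perturbation of the law. It uses neither free sites nor Sperner's theorem.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main result and background}
The \emph{Anderson model} \cite{And58} describes an electron in a disordered crystal by the operator
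\[
H=-\Delta+\lambda V\quad\text{on }\ell^2(\Z^d),\qquad\lambda>0.
\]
Here $-\Delta=2d-A$, with $A$ the adjacency operator, and the $V_x$ are independent with a common law $\mu$. For an alloy of finitely many species, $\mu$ is finitely supported. Scaling theory \cite{AALR79} predicts that in two dimensions all states are localized, however weak the disorder.

We call $H$ \emph{localized} in an open interval $I$ if two things hold. Almost surely, its spectrum in $I$ is pure point, with exponentially decaying eigenfunctions. And for every compact interval $J\subset I$ and every $n>0$,
\begin{equation}\label{eq:dl}
\E\Big[\sup_{t\in\R}\big\|\langle X\rangle^ne^{-itH}P_H(J)\delta_0\big\|\Big]<\infty,
\end{equation}
where $P_H(J)$ is the spectral projection and $\langle X\rangle$ is multiplication by $1+|x|$. We call $H$ \emph{completely localized} if it is localized in $\R$.

Fix $s\in(0,1)$. Let $\cP_s$ be the space of laws on $\R$ with finite $s$-th absolute moment, with the Wasserstein distance
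\[
d_s(\mu,\mu')=\min\big\{\E|V-V'|^s:\ V\sim\mu,\ V'\sim\mu'\big\}.
\]
This space is complete, and the finitely supported laws are dense in it \cite[Chapter 6]{Vil09}. It contains the Cauchy law $\gamma_\sigma$, whose density is $\sigma/(\pi(v^2+\sigma^2))$.

\begin{theorem}\label{thm:main}
Let $d=2$ and $\lambda_0>0$. For every $\nu\in\cP_s$ and $\sigma>0$ there is $\delta_*>0$ such that $H$ is completely localized whenever
\[
\lambda\ge\lambda_0\qquad\text{and}\qquad d_s(\mu,\nu*\gamma_\sigma)<\delta_*.
\]
In particular, there is an open dense set of laws $\mu\in\cP_s$ for which $H$ is completely localized at every $\lambda\ge\lambda_0$.
\end{theorem}

No regularity of $\mu$ is assumed, so the theorem applies to discrete disorder.

\begin{corollary}\label{cor:main}
Let $d=2$ and $\lambda_0>0$.
\begin{enumerate}
\item Let $\mu_N$ be uniform on the $N$ points $\cot(\pi(k-\frac12)/N)$, $1\le k\le N$. If $N$ is large enough, then $H$ with law $\mu_N$ is completely localized at every $\lambda\ge\lambda_0$.
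\item Every law in $\cP_s$, in particular every Bernoulli law, is a limit of finitely supported laws for which $H$ is completely localized at every $\lambda\ge\lambda_0$.
\item There is a dense $G_\delta$ subset of $\cP_s$, consisting of singular laws, for which $H$ is completely localized at every $\lambda>0$.
\end{enumerate}
\end{corollary}

The passage to discrete laws works in every dimension. Write $|\cdot|$ for the maximum norm on $\Z^d$, $Q_L(a)=\{x:|x-a|\le L\}$ and $Q_L=Q_L(0)$. A subscript $Q$ on an operator denotes its Dirichlet restriction to $Q$.

\begin{theorem}\label{thm:stable}
Let $d\ge1$, let $\mu_0\in\cP_s$ have a bounded density, and let $\mathcal K\subset(0,\infty)\times\R$ be compact. Suppose there are $t\in(0,1)$ and $C,m_0>0$ such that, for the law $\mu_0$,
\begin{equation}\label{eq:fm}
\E\big|(H_{Q_L}-E)^{-1}(0,y)\big|^t\le Ce^{-m_0L}\qquad\text{for all }(\lambda,E)\in\mathcal K,\ L\ge1,\ |y|=L.
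\end{equation}
Then there is $\delta_*>0$ such that, if $d_s(\mu,\mu_0)<\delta_*$, the operator $H$ with law $\mu$ is localized in every open interval $I$ with $\{\lambda\}\times I\subset\mathcal K$.
\end{theorem}

Thus localization proved by fractional moments \cite{AM93} survives every sufficiently fine discretization of the law. We now describe the earlier work.

\smallskip\noindent\textbf{The planar problem.}
In one dimension, localization holds at all energies for regular and singular laws alike \cite{CKM87}. For $d\ge2$, multiscale analysis \cite{FS83,vDK89} and fractional moments \cite{AM93} treat regular laws at large disorder or near spectral edges. Recently OpenAI \cite{Ope26} proved that on $\Z^2$ the spectrum is pure point at every positive disorder, for the uniform law on an interval. That theorem does not assert exponential decay or dynamical localization, and its proof uses the density of the law.

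\smallskip\noindent\textbf{Discrete disorder.}
Bourgain and Kenig \cite{BK05} proved localization near the bottom of the spectrum for Bernoulli potentials in the continuum. The lattice problem was solved by Ding and Smart \cite{DS20} for $d=2$, by Li and Zhang \cite{LZ22} for $d=3$, and by Li, Liu and Zhang \cite{LLZ26} for all $d$. At large disorder, Li \cite{Li22} treated the planar Bernoulli model away from finitely many energies, and Imbrie \cite{Imb21} treated laws with a large number of equally spaced values.

All these results start from a regime where the initial decay is perturbative. The free-site method of \cite{BK05} moreover needs this decay to survive arbitrary changes of the potential on a set of positive density. Such an estimate is not available in the bulk at weak disorder. We know of no earlier localization result there for a finitely supported law in dimension two.

\subsection{Proof strategy}
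We first prove \eqref{eq:fm} at all energies for $\nu*\gamma_\sigma$ on $\Z^2$, and then prove Theorem \ref{thm:stable}.

\smallskip\noindent\textbf{Ports and loss of energy.}
Replacing the Cauchy summand at a site by $-i\sigma$ turns that site into a scattering channel, called a port. The scattering probabilities define a Dirichlet energy, which decreases on average when a port is closed by restoring its Cauchy value. Suppose that transmission across annuli is bounded below over a long range of scales. We show that closing the ports of a square then lowers the energy by a fixed multiple of its area. Repeating this at many scales would make the energy negative. So transmission is small at some scale, and exponential decay follows.

\smallskip\noindent\textbf{A ladder of sites.}
A law close to $\nu*\gamma_\sigma$ inherits this decay on a finite range of scales, and multiscale analysis then needs a Wegner estimate. Let $u,u'$ be real eigenfunctions for two potentials $v,v'$, with eigenvalues $E,E'$. Then
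\begin{equation}\label{eq:green}
\sum_x(v_x-v'_x)u(x)u'(x)=(E-E')\langle u,u'\rangle.
\end{equation}
Suppose $E$ and $E'$ are very close, and $v,v'$ differ only at sites $x_1,\dots,x_k$ along which $|u|$ and $|u'|$ fall geometrically through the same levels. The first site where the potentials differ dominates the sum, so the difference there must be small. Thus resonance nearly prescribes $k$ independent variables. A resonant eigenfunction always has such a ladder of sites, because it decays in the good region and the equation limits how fast it can do so. A union bound over ladders finishes the estimate. No perturbation theory for eigenvalues is used, so other nearby eigenvalues play no role.

\subsection{Discussion on scope and sources}
We do not prove complete localization for the two-point law. The radius $\delta_*$ that we obtain is much smaller than the distance from $\nu$ to $\nu*\gamma_\sigma$. Our finitely supported laws therefore have many atoms, including rare large ones. At small $\lambda$ the potential $\lambda V$ is small in probability, but not uniformly small.

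The port energy, its monotonicity, and the idea of playing small planar capacity against a mean value inequality are taken from \cite{Ope26}. Sections \ref{sec:ports} and \ref{sec:cauchy} are a version of that mechanism for an exact Cauchy summand. We give them in full because we need an exponential bound on Dirichlet squares that is uniform in the energy. The cone step and the way we steer it away from the boundary follow \cite{LZ22} and \cite[Lemma 4.1]{LLZ26}. The use of sites at successive distances to move an eigenvalue by successively smaller amounts is also central in \cite{Imb21}.

\smallskip\noindent\textbf{Organization.}
Section \ref{sec:ports} sets up the port system, and Section \ref{sec:cauchy} proves decay in the presence of a Cauchy summand. Section \ref{sec:msa}, which does not use ports, contains the Wegner estimate, the multiscale analysis and the proofs of the results above.

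\section{The port system}\label{sec:ports}

In this section and the next, $d=2$ and $\sigma>0$ is fixed. The $W_x$ are i.i.d.\ real random variables with an arbitrary law, and the $\xi_x$ are i.i.d.\ with law $\gamma_1$, independent of $W$. No constant depends on the law of $W$. For a matrix $G$, we write $G_{XY}$ for its block with rows in $X$ and columns in $Y$.

\begin{definition}
For a finite set $\Lambda\subset\Z^2$ and a nonrandom set $O\subset\Lambda$ of \emph{open ports}, put
\[
h^O=-A_\Lambda+W+\sigma\xi\one_{\Lambda\setminus O}-i\sigma\one_O,\qquad G^O=(h^O)^{-1},\qquad S^O=1+2i\sigma G^O_{OO}.
\]
The \emph{energy} of a function $f:O\to\R^k$ is
\[
\cE^O(f)=\frac12\sum_{j,l\in O}|S^O_{jl}|^2\,\|f_j-f_l\|_2^2,
\]
and $\cE^O(f,g)$ is the associated bilinear form. Let $\cF_O$ be the $\sigma$-field generated by $W$ and $(\xi_x)_{x\notin O}$.
\end{definition}

The determinant of $h^O$ is a polynomial in $\xi$ that does not vanish at $\xi\equiv-i$. Hence $G^O$ exists almost surely.

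\subsection{Closing ports}
Let $O'\subset O$. Write $S^O$ in blocks according to $O'$ and $O\setminus O'$, and define
\begin{equation}\label{eq:Sz}
S^O=\begin{pmatrix}S_0&T\\T^\top&B\end{pmatrix},\qquad
Z=\operatorname{diag}\Big(\frac{\xi_x+i}{\xi_x-i}\Big)_{x\in O\setminus O'},\qquad
S(z)=S_0+zTZ(1-zBZ)^{-1}T^\top.
\end{equation}

\begin{lemma}\label{lem:close}
The matrix $S^O$ is symmetric and unitary, and $\|G^O_{OO}\|\le1/\sigma$. Almost surely $S^{O'}=S(1)$, the function $S(z)$ is analytic on the closed unit disc, and it is unitary on the circle. Given $\cF_O$, the diagonal entries of $Z$ are independent and uniform on the circle. In particular, $S^{O'}$ has the same conditional law as $S(z)$, with $z$ an independent uniform point of the circle.
\end{lemma}

\begin{proof}
Symmetry holds because $h^O$ is symmetric. The identity $G-G^*=2i\sigma G^*\one_OG$ gives $S^*S=1$, and hence the norm bound. Since $h^{O'}=h^O+\sigma(\xi+i)\one_{O\setminus O'}$, the Woodbury formula gives
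\[
S^{O'}=S_0-T\big(B-1+2i(\xi+i)^{-1}\big)^{-1}T^\top=S(1).
\]
The map $\xi\mapsto(\xi+i)/(\xi-i)$ sends $\gamma_1$ to the uniform law on the circle. For all but finitely many $z$ on the circle, $S(z)$ is the matrix $S^{O'}$ for another real choice of $\xi$, so it is unitary. The rational function $S(z)$ therefore has no pole on the circle. It has none inside because $\|B\|\le1$.
\end{proof}

The next lemma is the exact Cauchy case of the comparison in \cite{Ope26}.

\begin{lemma}\label{lem:energy}
If $O'\subset O$ and $f$ is $\cF_O$-measurable, then
\begin{equation}\label{eq:mono}
\E[\cE^{O'}(f)\mid\cF_O]\le\cE^O(f).
\end{equation}
For every nonrandom $f:\Lambda\to\R^k$ and every $O$,
\begin{equation}\label{eq:cap}
\E\,\cE^O(f)\le4\sigma^{-2}\sum_{\text{edges }xy\text{ of }\Lambda}\|f_x-f_y\|_2^2.
\end{equation}
\end{lemma}

\begin{proof}
It suffices to close one port $a$. Let $u$ be the column $T$, let $\beta=S^O_{aa}$, and let $\tau=\|u\|^2=1-|\beta|^2$. If $\tau=0$, the energy does not change. Otherwise $S^{O'}=S_0+\eta uu^\top$, where $\eta=z/(1-\beta z)$ has mean zero and $\E|\eta|^2=1/\tau$. Thus
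\[
\E\big[|S^{O'}_{jl}|^2\mid\cF_O\big]=|S^O_{jl}|^2+|u_j|^2|u_l|^2/\tau.
\]
The last term contributes $\min_c\sum_j|u_j|^2\|f_j-c\|_2^2$ to the energy. This is at most the value at $c=f_a$, which is the part of $\cE^O(f)$ involving $a$. This proves \eqref{eq:mono}.

For \eqref{eq:cap} we may now take $O=\Lambda$ and $k=1$. With $F=\operatorname{diag}(f)$, we have $\cE^\Lambda(f)=\frac12\|[F,S^\Lambda]\|_{\HS}^2$ and $[F,S^\Lambda]=2i\sigma G^\Lambda[F,A_\Lambda]G^\Lambda$. Now use $\|G^\Lambda\|\le1/\sigma$.
\end{proof}

\subsection{Fractional moments and thick walls}
Part (2) below is a known dimension-free bound; see \cite[Lemma 3.1]{AENSS06} and \cite{Ope26}.

\begin{lemma}\label{lem:moment}
\begin{enumerate}
\item If $X,Y\subset O'\subset O$ are disjoint, then $\E\|G^O_{XY}\|_{\HS}^{1/2}\le\E\|G^{O'}_{XY}\|_{\HS}^{1/2}$.
\item Let $B,T_1,T_2$ be nonrandom with $\|B\|\le1$, and let $Z$ be diagonal with independent entries uniform on the circle. With an absolute constant $C$,
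\[
\E\|T_1Z(1-BZ)^{-1}T_2\|_{\HS}^{1/2}\le C\|T_1\|_{\HS}^{1/2}\|T_2\|_{\HS}^{1/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because $\|S(z)_{XY}\|_{\HS}^{1/2}$ is subharmonic and $S(0)=S_0$.

For (2), let $N$ be a contraction. The function $\varphi(z)=\langle u,(1-zN)^{-1}u\rangle$ has nonnegative real part in the disc, so $|\varphi|^{1/2}\le\sqrt2\operatorname{Re}\varphi^{1/2}$. By the mean value property and Fatou's lemma, the mean of $|\varphi|^{1/2}$ on the circle is at most $\sqrt2\|u\|$. By polarization, the mean of $|\langle u',(1-zN)^{-1}u\rangle|^{1/2}$ is at most $C(\|u\|\|u'\|)^{1/2}$.

Let $\eta,\eta'$ be vectors of independent fair signs. For any matrix $Y$, the variable $|\eta^\top Y\eta'|$ has second moment $\|Y\|_{\HS}^2$ and fourth moment at most $9\|Y\|_{\HS}^4$. H\"older's inequality gives $\E|\eta^\top Y\eta'|^{1/2}\ge c\|Y\|_{\HS}^{1/2}$. Replace $Z$ by $zZ$, and apply the scalar bound with $N=BZ$, $u=T_2\eta'$ and $u'=(\eta^\top T_1Z)^*$. Averaging over the signs proves (2).
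\end{proof}

\begin{lemma}\label{lem:wall}
Suppose $O$ contains $\cB=Q_{\rho+w}\setminus Q_\rho$. Let $I=O\cap Q_\rho$ and $J=O\setminus Q_{\rho+w}$. Then $\|S^O_{JI}\|\le4(1+\sigma/8)^{1-w}$.
\end{lemma}

\begin{proof}
Let $\omega(x)=(1+\sigma/8)^{\min(\max(|x|-\rho-1,0),\,w-1)}$. This weight varies only along edges inside $\cB$. Hence $\omega h^O\omega^{-1}=h^O+K$, with $K$ supported on $\cB\times\cB$ and $\|K\|\le\sigma/2$. The matrix $\widetilde G=\omega G^O\omega^{-1}$ satisfies $\widetilde G=G^O-G^OK\widetilde G$. Restricting to $O\times O$ gives $\|\widetilde G_{OO}\|\le2/\sigma$, which implies the claim.
\end{proof}

\section{Exponential decay with a Cauchy summand}\label{sec:cauchy}

\begin{theorem}\label{thm:cauchy}
There are $C,m_0>0$, depending only on $\sigma$, such that $h=-A+W+\sigma\xi$ satisfies
\[
\E|h_{Q_N}^{-1}(0,y)|^{1/2}\le Ce^{-m_0N}\qquad\text{for all }N\ge1,\ |y|=N.
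\]
\end{theorem}

\subsection{Blocks and a finite-size criterion}
For an integer $L\ge10$, define
\begin{gather*}
X=\{x\in[0,L)^2\cap\Z^2:\ x_1\le1\text{ or }x_2\le1\},\qquad X_a=X+La,\\
\cC=\bigcup_{|a|=2}X_a,\qquad\Lambda_0=[-2L+1,2L]^2\cap\Z^2.
\end{gather*}
Then $\cC\subset Q_{3L}$, and every edge leaving $\Lambda_0$ has both endpoints in $\cC$. Both $\cC$ and $\Z^2\setminus\Lambda_0$ are at distance at least $L$ from $X$. In the volume $\Lambda_0$, open the ports $X\cup(\cC\cap\Lambda_0)$ and set
\[
g(L)=\E\|G_{X,\cC\cap\Lambda_0}\|_{\HS}^{1/2}.
\]
In a larger volume $\Lambda$, put $\Gamma(a,y)=\E\|G^{X_a\cup\{y\}}_{X_a,y}\|^{1/2}$. The second inequality below is a block version of the criteria in \cite{ASFH01}.

\begin{lemma}\label{lem:cut}
Let $\Lambda\supset Q_{3L}$. If $O\supset X\cup\cC$ and $O\cap\Lambda_0=X\cup(\cC\cap\Lambda_0)$, then
\begin{equation}\label{eq:lower}
\E\|S^O_{X\cC}\|_{\HS}^{1/2}\ge c_\sigma g(L).
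\end{equation}
For every $y\in\Lambda\setminus Q_{3L}$,
\begin{equation}\label{eq:lieb}
\Gamma(0,y)\le C_\sigma g(L)\sum_{|a|=2}\Gamma(a,y).
\end{equation}
\end{lemma}

\begin{proof}
Write $G=G^O$, and let $\widehat G$ be the inverse after deleting the edges leaving $\Lambda_0$. Then
\[
G=\widehat G-\widehat GKG=\widehat G-GK\widehat G,
\]
where $K$ is supported on $\cC\times\cC$ and $\|K\|\le2$. Both $G_{\cC\cC}$ and $\widehat G_{\cC\cC}$ have norm at most $1/\sigma$. So $\|G_{X\cC}\|_{\HS}$ and $\|\widehat G_{X\cC}\|_{\HS}$ agree up to a factor $1+2/\sigma$. This gives \eqref{eq:lower}.

Now take $O=X\cup\cC\cup\{y\}$. In the same way, $\|G_{\cC y}\|$ and $\|\widehat G_{\cC y}\|$ agree up to a factor $1+2/\sigma$. Also $\|G_{Xy}\|\le2\|\widehat G_{X\cC}\|_{\HS}\|G_{\cC y}\|$, because $\widehat G_{Xy}=0$. Close $\cC$, and apply Lemma \ref{lem:close} and Lemma \ref{lem:moment}(2). With constants depending on $\sigma$, we get
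\[
\Gamma(0,y)\le C\,\E\big(\|\widehat G_{X\cC}\|_{\HS}\|\widehat G_{\cC y}\|\big)^{1/2}
=Cg(L)\,\E\|\widehat G_{\cC y}\|^{1/2}\le C'g(L)\sum_{|a|=2}\E\|G_{X_a,y}\|^{1/2}.
\]
The equality holds because the two factors depend on the variables inside and outside $\Lambda_0$, respectively. Lemma \ref{lem:moment}(1) bounds each summand by $\Gamma(a,y)$.
\end{proof}

\subsection{Loss of energy in one square}
Let $\mathbf x:\Z^2\to\R^2$ be the identity map. Given an integer $M\ge10$, set
\[
r=4L,\qquad\rho=Mr,\qquad R=M^2r,\qquad w=\lceil\sqrt L\rceil,\qquad\cB=Q_{\rho+w}\setminus Q_\rho.
\]
We call $X\cup\cC\cup\cB$ the \emph{frame} of the square $Q_R$.

\begin{proposition}\label{prop:loss}
For every $g_0>0$ there are $M$ and $c_1>0$, depending only on $\sigma$ and $g_0$, such that the following holds for all $L$ large in terms of $\sigma$ and $g_0$. Suppose $g(L)\ge g_0$, $Q_R\subset\Lambda\subset Q_{L^2}$, and $O$ contains the frame of $Q_R$. Then
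\[
\E\,\cE^{O\setminus Q_R}(\mathbf x)\le\E\,\cE^O(\mathbf x)-c_1R^2.
\]
\end{proposition}

\begin{proof}
Put $I=O\cap Q_r$ and $J=O\setminus Q_R$. We close the ports in three stages,
\[
O\ \supset\ O_1=I\cup\cB\cup J\ \supset\ O_2=I\cup J\ \supset\ J.
\]

\smallskip\noindent\textbf{Step 1: a good event for $O_1$.}
Let $\varphi(x)=(1-\dist(x,X)/L)_+$ and $O'=(O_1\setminus\Lambda_0)\cup X\cup\cC$. We have $\cE^{O'}(\varphi)\ge\|S^{O'}_{X\cC}\|_{\HS}^2$. By \eqref{eq:mono}, the conditional Jensen inequality and \eqref{eq:lower},
\[
\E\,\cE^{O_1}(\varphi)^{1/4}\ge\E\,\cE^{O'}(\varphi)^{1/4}\ge c_\sigma g_0.
\]
Also $\E\,\cE^{O_1}(\varphi)\le C\sigma^{-2}$ by \eqref{eq:cap}. The Paley--Zygmund inequality gives $\kappa=\kappa(\sigma,g_0)\in(0,1)$ such that $\P[\cE^{O_1}(\varphi)\ge\kappa]\ge\kappa$.

Let $\chi$ equal $1$ on $Q_{2\rho}\setminus Q_\rho$, vanish on $Q_r$ and outside $Q_R$, and interpolate linearly in $\log|x|$ in between. Put
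\[
\theta=\|S^{O_1}_{O_2,\cB}\|_{\HS}^2=\cE^{O_1}(\chi).
\]
In two dimensions \eqref{eq:cap} gives $\E\theta\le C\sigma^{-2}/\log M$. Fix $M$ so large that the event
\[
\Omega=\{\cE^{O_1}(\varphi)\ge\kappa,\ \theta\le\kappa/100\}\in\cF_{O_1}
\]
has probability at least $\kappa/2$.

Let $a=S^{O_1}_{II}$, and let $F_1,F_2$ be multiplication by the two coordinates. Define
\[
\theta'=\tr(1-aa^*),\qquad e_I=\frac12\sum_{k=1}^2\|[F_k,a]\|_{\HS}^2.
\]
The number $\theta'$ is the total scattering probability from $I$ to $\cB\cup J$. By Lemma \ref{lem:wall}, $\theta'\le\theta+o(1)$ as $L\to\infty$. Since $\varphi$ is $1/L$-Lipschitz and vanishes on $\cB\cup J$, we have $\cE^{O_1}(\varphi)\le e_I/L^2+\theta'$. Thus, on $\Omega$,
\begin{equation}\label{eq:omega}
\theta'\le\kappa/50,\qquad e_I\ge\kappa L^2/2.
\end{equation}

\smallskip\noindent\textbf{Step 2: an analytic function.}
Let $\psi=\mathbf x\one_I$. Let $S(z)$ be the function \eqref{eq:Sz} for the closing from $O_1$ to $O_2$, and define
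\[
\zeta(z)=\sum_{k=1}^2\Big(\tr(\one_IF_k^2)-\tr\big(\one_IF_kS(z)F_kS(z)^{-1}\big)\Big).
\]
On the circle, $S(z)^{-1}=S(z)^*$, and the matrix $(|S(z)_{jl}|^2)$ is symmetric and stochastic. So there $\zeta(z)$ is the bilinear energy of $\mathbf x$ and $\psi$, computed with $S(z)$. The product $\zeta(z)\det S(z)$ is analytic on the closed disc, and $|\det S(z)|=1$ on the circle. By the mean value property and Lemma \ref{lem:close},
\begin{equation}\label{eq:submean}
\E\big[|\cE^{O_2}(\mathbf x,\psi)|\ \big|\ \cF_{O_1}\big]\ge|\det S_0|\,|\zeta(0)|
\end{equation}
whenever $S_0$ is invertible.

Work on $\Omega$. The nonnegative matrix $1-S_0^*S_0$ has trace $\theta\le1/100$. Hence $|\det S_0|\ge1/2$, and all singular values of $S_0$ exceed $0.99$. By Lemma \ref{lem:wall}, the blocks of $S_0$ between $I$ and $J$ have norm at most $Ce^{-c\sqrt L}$. Deleting them leaves a matrix whose inverse has norm at most $2$. It changes $\zeta(0)$ by $o(1)$, since $\Lambda\subset Q_{L^2}$. With traces now taken on $I$,
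\[
\zeta(0)+o(1)=\sum_k\big(\tr F_k^2-\tr(F_kaF_ka^{-1})\big)=\frac12\sum_k\tr\big([F_k,a][a^{-1},F_k]\big).
\]
Write $a^{-1}=a^*+a^{-1}(1-aa^*)$. The term $a^*$ contributes exactly $e_I$. The other term has Hilbert--Schmidt norm at most $2\theta'$, and $\|F_k\one_I\|\le r$. It therefore contributes at most $4r\theta'\sqrt{e_I}$ in absolute value, which is at most $e_I/2$ by \eqref{eq:omega}. So $|\zeta(0)|\ge\kappa L^2/5$ on $\Omega$, and \eqref{eq:submean} yields
\begin{equation}\label{eq:drift}
\E|\cE^{O_2}(\mathbf x,\psi)|\ge\kappa^2L^2/20.
\end{equation}

\smallskip\noindent\textbf{Step 3: the loss.}
On $O_2$, the function $\psi$ agrees with $\mathbf x$ times a cutoff that falls linearly from $1$ to $0$ between radii $r$ and $2r$. So \eqref{eq:cap} gives $\E\,\cE^{O_2}(\psi)\le C\sigma^{-2}L^2$. Put $t=\cE^{O_2}(\mathbf x,\psi)/\cE^{O_2}(\psi)$, with $0/0=0$. The function $\mathbf x-t\psi$ is $\cF_{O_2}$-measurable and equals $\mathbf x$ on $J$. By \eqref{eq:mono} and Cauchy--Schwarz,
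\[
\E\,\cE^J(\mathbf x)\le\E\,\cE^{O_2}(\mathbf x)-\E\frac{\cE^{O_2}(\mathbf x,\psi)^2}{\cE^{O_2}(\psi)}
\le\E\,\cE^O(\mathbf x)-\frac{(\E|\cE^{O_2}(\mathbf x,\psi)|)^2}{\E\,\cE^{O_2}(\psi)}.
\]
By \eqref{eq:drift}, the last fraction is at least $c\sigma^2\kappa^4L^2=c_1R^2$.
\end{proof}

\subsection{Iteration over scales and the proof of decay}

\begin{proposition}\label{prop:small}
For every $g_0>0$ there is $L_*=L_*(\sigma,g_0)$ such that $g(L)<g_0$ for some $L\in[10,L_*]$.
\end{proposition}

\begin{proof}
Take $M,c_1$ from Proposition \ref{prop:loss}, and an integer $n>320/(c_1\sigma^2)$. Let $K$ be a large absolute integer, and then let $L_0$ be large. Put $L_j=K^jL_0$ and $R_j=4M^2L_j$ for $0\le j<n$. Suppose that $g(L_j)\ge g_0$ for all these $j$.

Let $\Lambda=Q_{10R_{n-1}}$. The squares of level $j$ are the sets $Q_{R_j}(c)\subset\Lambda$ with $c\in3R_j\Z^2$. They are pairwise disjoint, and their number lies between $|\Lambda|/(20R_j^2)$ and $|\Lambda|/R_j^2$. Discard every square that meets the frame of a square of higher level.

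A frame of level $i$ is covered by a bounded number of rectangles, of length $O(R_i)$ and width $O(\sqrt{L_i})$. For $j<i$, it meets $O(R_i(R_j+\sqrt{L_i})/R_j^2)$ squares of level $j$. So the discarded fraction at level $j$ is at most
\[
C\sum_{i>j}\big(K^{j-i}+L_0^{-1/2}\big)\le\tfrac12,
\]
by the choice of $K$ and $L_0$.

Start with all ports open, and close the remaining squares one at a time, in increasing order of level. The frame of each square is still open when its turn comes. By translation invariance, Proposition \ref{prop:loss} applies at every step. The expected energy of $\mathbf x$ therefore drops by at least $nc_1|\Lambda|/40$ in total. By \eqref{eq:cap} it started at no more than $8\sigma^{-2}|\Lambda|$. This contradicts the choice of $n$, since energies are nonnegative.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cauchy}]
Choose $L\le L_*$ with $16C_\sigma g(L)\le e^{-1}$, where $C_\sigma$ is from \eqref{eq:lieb}. Let $\Lambda=Q_N$ with $N>3L$. The translate of \eqref{eq:lieb} applies to the block $X_a$ as long as $L|a|+3L<N$, and we always have $\Gamma(a,y)\le\sigma^{-1/2}$. Iterating gives
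\[
\Gamma(0,y)\le\sigma^{-1/2}e^{2-N/(2L)}.
\]
Next close $X\setminus\{0\}$. A row of a unitary matrix has norm one, so Lemma \ref{lem:moment}(2) gives $\E|G^{\{0,y\}}(0,y)|^{1/2}\le C\Gamma(0,y)$. For $N\le3L$ we simply use $|G^{\{0,y\}}(0,y)|\le1/\sigma$.

Finally, close the ports at $0$ and $y$ in turn. By the rank-one formula, each closing multiplies $G(0,y)$ by $(1-z)/(1-\beta z)$, where $|\beta|\le1$ and $z$ is uniform on the circle. This factor has a uniformly bounded moment of order $1/2$. The theorem follows with $m_0=1/(2L_*)$.
\end{proof}

\section{Wegner estimate and multiscale analysis}\label{sec:msa}

Now $d\ge1$ is arbitrary and $h=-A+v$, with i.i.d.\ real $v_x$. Later we take $v=\lambda V+2d-E$. Fix $m\in(0,1]$. For parameters $b\ge e$ and $\delta\in(0,1)$, we assume
\begin{equation}\label{eq:hyp}
\E|v_0|^s\le b^s,\qquad\sup_{a\in\R}\P[|v_0-a|\le\delta]\le\delta^{1/2}.
\end{equation}
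The second condition concerns a single value of $\delta$, so it allows atoms. Decay will be measured in powers of $b$, which keeps the estimates uniform at large energy and coupling. In the next two subsections, ``large $L$'' depends on $d,s,m,\delta$, but not on $b$ or on the law.

\begin{definition}
The cube $Q=Q_L(a)$ is \emph{good} if $h_Q$ is invertible and
\[
\|h_Q^{-1}\|\le b^{L^{2/3}},\qquad d\sum_{|y-a|=L}|h_Q^{-1}(a,y)|\le b^{-m(L+\sqrt L)}.
\]
Otherwise it is \emph{bad}. With $\ell=\lfloor\sqrt L\rfloor$, let $\Omega_L$ be the event that $Q_L$ does not contain four pairwise disjoint bad cubes of radius $\ell$.
\end{definition}

\subsection{Wegner estimate}

\begin{lemma}\label{lem:wegner}
There is $\delta_0=\delta_0(d,s,m)>0$ with the following property. For each $\delta\le\delta_0$ there is $c=c(d,s,m,\delta)>0$ such that, under \eqref{eq:hyp}, for all large $L$ and all integers $r\in[L^{2/3},L]$,
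\[
\P\Big[\Omega_L\cap\big\{\dist(0,\spec h_{Q_r})\le b^{-L^{2/3}}\big\}\Big]\le e^{-c\ell}.
\]
\end{lemma}

\begin{proof}
Write $Q=Q_r$ and $\varepsilon=b^{-L^{2/3}}$, and set
\[
U=8db/\delta,\qquad\vartheta=1+\log(8d/\delta),\qquad K=8\lfloor m\ell/(16\vartheta)\rfloor.
\]
Then $U\le b^\vartheta$ and $U^K\le b^{m\ell/2}$. For large $L$ we also have $m\ell/(4\vartheta)\le K\le\ell$. On the event in question, there is a real $u$ with $h_Qu=Eu$, $|E|\le\varepsilon$ and $\|u\|_\infty=|u(y_0)|=1$ for some $y_0$. Extend $u$ by zero.

\smallskip\noindent\textbf{Step 1: a descending path.}
Let $y\in Q$ and $z=y\pm e_i\in Q$. The equation at $z$ gives a site $y'\ne y$, equal or adjacent to $z$, such that
\begin{equation}\label{eq:cone}
|u(y')|\ge\frac{|u(y)|}{2d+|v_z|}.
\end{equation}
Call this a step through $z$. It moves coordinate $i$ by one or two in the chosen direction, and each other coordinate by at most one.

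Start from $y_0$. For $i=1,\dots,d$ in turn, make $10\cdot2^{d-i}\ell$ steps in a fixed direction $\pm e_i$, chosen to point towards the origin at the start of that stage. Since $r\ge L^{2/3}$ is much larger than $\ell$, the path stays in $Q$. For $i<d$, coordinate $i$ ends its stage at distance at least $10\cdot2^{d-i}\ell$ from $\pm r$. Later stages move it by at most $10(2^{d-i}-1)\ell$.

Hence the points reached after $\ell$, $4\ell$, $7\ell$ and $10\ell$ steps of the last stage are centers of four disjoint cubes of radius $\ell$ inside $Q$. On $\Omega_L$, one of these cubes is good. Solving the equation for $u$ in that cube gives, at its center $p$,
\[
|u(p)|\le b^{-m\ell}+\varepsilon b^{\ell^{2/3}}|Q_\ell|^{1/2}\le b^{-m\ell/2}\le U^{-K}.
\]
The path from $y_0$ to $p$ has at most $10\cdot2^d\ell$ steps.

\smallskip\noindent\textbf{Step 2: two alternatives.}
Define
\[
\lev(y)=\lfloor-\log_U|u(y)|\rfloor,\qquad t_x=\lfloor\log_U(2d+|v_x|)\rfloor.
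\]
Along the path the level starts at $0$ and reaches at least $K$. By \eqref{eq:cone}, a step through $z$ raises it by at most $t_z+1$. Consider the record steps, where the running maximum of the level increases, until this maximum first reaches or exceeds $K$. There are at most $K$ of them, and a record step through $z$ skips at most $t_z$ integers. Their endpoints are distinct, so each $z$ is used at most $2d+1$ times.

Call $(x_1,\dots,x_K)\in Q^K$ a \emph{chain} if $\sum_j\|x_{j+1}-x_j\|_1\le2^{d+5}\ell$. The sites $z$ of the record steps form a chain in path order, after padding by repetition. So do the record sites of level below $K$, with $y_0$ included. We claim that one of the following holds.
\begin{enumerate}
\item[(A)] The distinct sites of some chain satisfy $\sum t_x\ge K/(4d+2)$.
\item[(B)] Some chain begins with $k=K/8$ distinct sites $x_1,\dots,x_k$ such that $|v_{x_j}|\le U$, and whose levels $l_j\in[0,K-1]$ satisfy $l_{j+1}\ge l_j+2$.
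\end{enumerate}
Indeed, if at least half of the integers $0,\dots,K-1$ are skipped, then (A) holds. Otherwise at least $K/2$ of them are levels of record sites. If at least $K/4$ of these sites have $t_x\ge1$, then (A) holds again. If not, at least $K/4$ have $t_x=0$. Half of those have levels of the same parity, which gives (B).

Counting by the first site and the increments, the number of chains is at most
\begin{equation}\label{eq:chains}
|Q|\,2^{dK}\binom{2^{d+5}\ell+dK}{dK}\le|Q|\,(C_d\vartheta/m)^{dK}.
\end{equation}

\smallskip\noindent\textbf{Step 3: the probability of (A).}
By \eqref{eq:hyp} and Markov's inequality, $\P[t_x\ge t]\le\delta^{st}$ for every integer $t\ge0$. Hence $\E\,\delta^{-st_x/2}\le2$ for small $\delta$. For a fixed chain, (A) therefore has probability at most $2^K\delta^{sK/(8d+4)}$.

\smallskip\noindent\textbf{Step 4: the probability of (B).}
Fix the sites $x_j$ and the levels $l_j$; there are at most $2^K$ choices of levels. Fix also the potential away from these sites. Let $\mathcal A\subset[-U,U]^k$ be the compact set of values $(v_{x_1},\dots,v_{x_k})$ for which $h_Q$ has a real eigenfunction $u$, with eigenvalue in $[-\varepsilon,\varepsilon]$, such that
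\[
\|u\|_\infty\le1,\qquad U^{-l_j-1}\le|u(x_j)|\le U^{-l_j}\quad(1\le j\le k).
\]
Take $v,v'\in\mathcal A$ that agree at $x_1,\dots,x_{j-1}$. The identity \eqref{eq:green} gives
\[
|v_{x_j}-v'_{x_j}|\,U^{-2l_j-2}\le2\varepsilon|Q|+2U\sum_{i>j}U^{-2l_i}\le2\varepsilon|Q|+4U^{-2l_j-3}.
\]
For large $L$ it follows that
\[
|v_{x_j}-v'_{x_j}|\le2\varepsilon|Q|b^{m\ell}+4/U\le\delta.
\]
So, given the first $j-1$ coordinates of a point of $\mathcal A$, its $j$-th coordinate lies in an interval of length $\delta$. By Fubini's theorem and \eqref{eq:hyp}, the set $\mathcal A$ has probability at most $\delta^{k/2}=\delta^{K/16}$.

Together with \eqref{eq:chains}, the last two steps bound the probability in the lemma by
\[
|Q|\,\big(2(C_d\vartheta/m)^d\big)^K\big(\delta^{sK/(8d+4)}+\delta^{K/16}\big).
\]
Since $\vartheta$ grows only logarithmically in $1/\delta$, this is at most $2|Q|e^{-K}$ for $\delta\le\delta_0$. The lemma follows.
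\end{proof}

\subsection{Multiscale analysis}
Put $P_L=\exp(-(\log L)^{3/2})$. The deterministic part of the next proof is a radial argument in the style of \cite{Chu12}.

\begin{proposition}\label{prop:msa}
For $\delta\le\delta_0$ there is $L_0=L_0(d,s,m,\delta)$ with the following property. Assume \eqref{eq:hyp} and let $L_1\ge L_0$. If $\P[Q_L\text{ is bad}]\le P_L$ for all $L\in[L_1,L_1^2)$, then the same holds for all $L\ge L_1$.
\end{proposition}

\begin{proof}
We use induction on $L\ge L_1^2$. By independence,
\[
\P[\Omega_L^c]\le(|Q_L|P_\ell)^4\le P_L/2,
\]
since $4\cdot2^{-3/2}>1$. By Lemma \ref{lem:wegner}, outside a further event of probability $Le^{-c\ell}\le P_L/2$, we have
\begin{equation}\label{eq:nr}
\|h_{Q_r}^{-1}\|\le b^{L^{2/3}}\qquad\text{for all }r\in[L^{2/3},L].
\end{equation}
It remains to show that $\Omega_L$ and \eqref{eq:nr} make $Q_L$ good.

Fix $y$ with $|y|=L$. Put $f(x)=|h_{Q_L}^{-1}(x,y)|$ and $M(r)=\max_{Q_r}f$. On $\Omega_L$, the values $|x|$ at the centers of bad cubes $Q_\ell(x)\subset Q_L$ lie in three intervals of length $4\ell$. Removing these from $\{0,\dots,L\}$ leaves at most four intervals $[r_1,r_2]$, of total length at least $L-20\ell$.

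Set $m'=m(\ell+\sqrt\ell)/(\ell+1)$. If $r_1\le|x|<r_2-\ell$, then $Q_\ell(x)$ is good and does not contain $y$. The resolvent identity gives
\[
f(x)\le b^{-m'(\ell+1)}\max_{|x'-x|=\ell+1}f(x').
\]
Iterate this until the radius leaves $[r_1,r_2-\ell)$. For $r$ in that range we obtain
\begin{equation}\label{eq:sphere}
\max_{|x|=r}f(x)\le\max\big\{b^{-m'(r-r_1)}M(r_1),\ b^{-m'(r_2-\ell-r)}M(r_2)\big\}.
\end{equation}
Suppose that $r=r_1+\lceil3L^{2/3}/m\rceil$ lies in the range. The resolvent identity for $Q_{r-1}$ and \eqref{eq:nr} give $M(r_1)\le b^{2L^{2/3}}\max_{|x|=r}f(x)$. When we insert \eqref{eq:sphere}, its first term can be absorbed into the left side. Hence
\[
M(r_1)\le b^{10L^{2/3}-m'(r_2-r_1)}M(r_2).
\]
If $r$ is not in the range, the interval is so short that this inequality is trivial.

Combine the intervals, using that $M$ is nondecreasing and $M(L)\le b^{L^{2/3}}$. This gives
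\[
f(0)\le b^{41L^{2/3}+40\ell-m'L}.
\]
Since $m'L\ge mL+\frac12mL^{3/4}$, summing over $y$ shows that $Q_L$ is good for large $L$.
\end{proof}

\subsection{Localization}
We use the following result of von Dreifus and Klein, valid for any i.i.d.\ potential. Let $\Lambda_L(x)=Q_{\lfloor L/2\rfloor}(x)$. Call this cube $(m,E)$-regular if $E\notin\spec H_{\Lambda_L(x)}$ and $|(H_{\Lambda_L(x)}-E)^{-1}(x,y)|\le e^{-mL/2}$ for all $y$ on its inner boundary. Let $\mathrm R(L,m)$ be the statement that, whenever $|x-y|>L$,
\[
\P\big[\text{for every }E\in I_0,\ \Lambda_L(x)\text{ or }\Lambda_L(y)\text{ is }(m,E)\text{-regular}\big]\ge1-L^{-2p}.
\]

\begin{theorem}[{\cite[Theorems 2.2 and 2.3]{vDK89}}]\label{thm:vdk}
Let $p>d$, $q>4p+6d$, $0<\beta<1$ and $0<m_2<m_1$. There are $\alpha\in(1,2)$ and $\bar L$, depending only on these numbers and $d$, such that the following holds for any interval $I_0$ and any $L_0>\bar L$. Suppose that $\mathrm R(L_0,m_1)$ holds, and that
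\[
\P\big[\dist(E,\spec H_{\Lambda_L(0)})<e^{-L^\beta}\big]\le L^{-q}
\]
whenever $L\ge L_0$ and $\dist(E,I_0)\le\frac12e^{-L^\beta}$. Then $\mathrm R(L_k,m_2)$ holds for all $k$, where $L_{k+1}=L_k^\alpha$. Moreover, almost surely $H$ has pure point spectrum in $I_0$, with exponentially decaying eigenfunctions.
\end{theorem}

\begin{lemma}\label{lem:loc}
Fix $\lambda$, $\mu$ and an open interval $I$. Suppose that for each $E\in I$ and all $L\ge L_1$, with probability at least $1-P_L$,
\[
\|(H_{Q_L}-E)^{-1}\|\le e^{CL^{2/3}},\qquad\max_{|y|=L}|(H_{Q_L}-E)^{-1}(0,y)|\le e^{-mL},
\]
where $C,m,L_1$ can be chosen uniformly on compact subsets of $I$. Then $H$ is localized in $I$.
\end{lemma}

\begin{proof}
Fix $E_0\in I$ and $p>d$. Take $\beta=3/4$, $m_1=m/2$, $m_2=m/4$ and $L_0$ large. By the resolvent identity, a cube $\Lambda_{L_0}(x)$ satisfying the two bounds at $E_0$ is $(m_1,E)$-regular for all $E$ in a small interval $I_0$ around $E_0$. Since $P_L$ decays faster than every power, Theorem \ref{thm:vdk} applies to $I_0$. This gives the spectral statement.

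The dynamical bound follows by the usual argument \cite{DS01}. Let $\phi$ run over an orthonormal basis of eigenfunctions with eigenvalues in $I_0$, and let $L_k<|y|\le L_{k+1}$. If $\Lambda_{L_k}(x)$ is regular at the eigenvalue of $\phi$, then $|\phi(x)|\le de^{-m_2L_k/2}\sum_w|\phi(w)|$, where $w$ runs over the outer boundary. Also $\sum_\phi|\phi(w)\phi(w')|\le1$ for all $w,w'$. By $\mathrm R(L_k,m_2)$, for any interval $J\subset I_0$,
\[
\E\sup_t|\langle\delta_y,e^{-itH}P_H(J)\delta_0\rangle|\le CL_k^{d-1}e^{-m_2L_k/2}+L_k^{-2p}\le C'|y|^{-p}.
\]
Taking $p>n+d$ and covering a compact interval by finitely many intervals $I_0$ proves \eqref{eq:dl}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Let $D$ bound the density of $\mu_0$, and let $\lambda_0$ be the smallest coupling in $\mathcal K$. Take $\delta_*\le1$ and $v=\lambda V+2d-E$. One value of $b\ge e$ gives the first condition in \eqref{eq:hyp} for all $(\lambda,E)\in\mathcal K$ and all $\mu$ within distance $1$ of $\mu_0$. Set $m=\min(1,m_0/(8\log b))$.

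An optimal coupling of $\mu$ and $\mu_0$ shows that, for all $a\in\R$ and $\tau>0$,
\begin{equation}\label{eq:conc}
\mu([a-\tau,a+\tau])\le4D\tau+\delta_*\tau^{-s}.
\end{equation}
Choose $\delta\le\delta_0$ with $4D\delta/\lambda_0\le\frac12\delta^{1/2}$. Taking $\tau=\delta/\lambda_0$, we see that the second condition in \eqref{eq:hyp} holds for all $\lambda\ge\lambda_0$ once $\delta_*$ is small.

For the law $\mu_0$, Wegner's estimate \cite{Weg81} gives $\P[\dist(E,\spec H_Q)\le\varepsilon]\le CD|Q|\varepsilon/\lambda$. Combine this with \eqref{eq:fm} and Markov's inequality. We get $L_1\ge L_0$ such that, for $L\ge L_1$ and $(\lambda,E)\in\mathcal K$, both bounds defining a good cube hold with an extra factor $\frac12$, with probability at least $1-P_L/2$.

By the resolvent identity there is $\eta>0$ such that, for $L<L_1^2$, such a cube remains good when each $V_x$ is changed by at most $\eta$. Couple $\mu$ and $\mu_0$ independently at each site. Some change in $Q_L$ exceeds $\eta$ with probability at most $|Q_L|\delta_*\eta^{-s}$. For small $\delta_*$, this is at most $P_L/2$ for all $L\in[L_1,L_1^2)$. Now Proposition \ref{prop:msa} and Lemma \ref{lem:loc} apply to $\mu$.
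\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mu_0=\nu*\gamma_\sigma$, whose density is at most $D=1/(\pi\sigma)$. Take $\delta_*\le1$ and $v=\lambda V+4-E$. There is a constant $K_s$, depending on $s$ and the $s$-th moment of $\mu_0$, such that the first condition in \eqref{eq:hyp} holds with
\[
b=b(\lambda,E)=e+K_s(\lambda+|E-4|).
\]

We first treat large $b$. Take $m=1/5$, choose $\delta$ as in the previous proof, and let $L_1=L_0(2,s,1/5,\delta)$. If $b$ is large and $|v_x|>\sqrt b$ throughout $Q_L$, a Neumann series gives $\|h_{Q_L}^{-1}\|\le1$ and $|h_{Q_L}^{-1}(0,y)|\le(4/\sqrt b)^L$ for $|y|=L$. So $Q_L$ is good. The hypothesis of Proposition \ref{prop:msa} therefore holds as soon as
\begin{equation}\label{eq:far}
\P[|v_0|\le\sqrt b]\le P_{L_1^2}/|Q_{L_1^2}|.
\end{equation}
If $\lambda\ge b^{3/4}$, the event in \eqref{eq:far} confines $V_0$ to an interval of length $2b^{-1/4}$, and we apply \eqref{eq:conc} with a small fixed $\tau$. If $\lambda<b^{3/4}$ and $b$ is large, the event forces $|V_0|\ge b^{1/4}/(4K_s)$, and we apply Markov's inequality. Thus there is $b_1$ such that, for small $\delta_*$, \eqref{eq:far} holds whenever $\lambda\ge\lambda_0$ and $b(\lambda,E)\ge b_1$.

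The remaining parameters lie in the compact set $\mathcal K=\{(\lambda,E):\lambda\ge\lambda_0,\ b(\lambda,E)\le b_1\}$. A sum of independent Cauchy variables is Cauchy, and the widths add. So under $\mu_0$ the potential $v$ has the law of $W+\lambda_0\sigma\xi$, for a suitable i.i.d.\ field $W$ independent of $\xi$. Theorem \ref{thm:cauchy}, with width $\lambda_0\sigma$, gives \eqref{eq:fm} on $\mathcal K$. The proof of Theorem \ref{thm:stable} then gives the conclusion of Proposition \ref{prop:msa} on $\mathcal K$, after decreasing $\delta_*$.

Hence, for each $\lambda\ge\lambda_0$, the hypothesis of Lemma \ref{lem:loc} holds with $I=\R$. Finally, $d_s(\nu*\gamma_\sigma,\nu)\le\sigma^s\E|\xi_0|^s\to0$ as $\sigma\to0$. So the union over $\nu$ and $\sigma$ of the balls just constructed is open and dense.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Let $Y$ be uniform on $(0,1)$. Then $\cot(\pi Y)$ has law $\gamma_1$, and $\cot(\pi(\lceil NY\rceil-\frac12)/N)$ has law $\mu_N$. Both are bounded in absolute value by $C/\min(Y,1-Y)$. Dominated convergence gives $d_s(\mu_N,\gamma_1)\to0$, so (1) follows from Theorem \ref{thm:main} with $\nu$ the point mass at $0$.

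Part (2) holds because the finitely supported laws are dense in every open subset of $\cP_s$.

For (3), let $\mathcal U_n$ be the open dense set given by Theorem \ref{thm:main} for $\lambda_0=1/n$. Let $\mathcal V_n$ consist of the laws that give mass greater than $1-1/n$ to some open set of Lebesgue measure less than $1/n$. The set $\mathcal V_n$ is open and contains all finitely supported laws. By Baire's theorem, $\bigcap_n(\mathcal U_n\cap\mathcal V_n)$ is a dense $G_\delta$ set, and it has the stated properties.
\end{proof}

\end{document}
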